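\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bV}{\mathbf V}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\Aut}{Aut}
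\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ab}{ab}

\title{Automorphism orbits and central leaves\\
in deformation spaces of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X_0$ be an isoclinic $p$-divisible group over an algebraically
closed field of characteristic $p$. We show that a closed subset of its
equicharacteristic deformation space is stable under an open subgroup of
$\Aut(X_0)$ if and only if it is a union of central leaves. The same holds
at supersingular points of Siegel modular varieties and at basic points
of Shimura varieties of Hodge type. This settles the local Hecke orbit
problem at these points. The case $\dim X_0=1$ is Chai's invariant-ideal
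conjecture, which was proved recently. Our result is an analogue of Zhao's
microlocal control of invariant ideals for a nonlinear action.
\end{abstract}

\section{Introduction}

Let $p$ be any prime, let $k$ be an algebraically closed field of
characteristic $p$, and let $X_0$ be a $p$-divisible group over $k$.
Write $R=k[[t_1,\ldots,t_N]]$ for its equicharacteristic deformation ring
and $\cX$ for the universal group over $\Spec R$. The compact group
$\Aut(X_0)$ acts on $R$. Which closed subsets of $\Spec R$ are stable
under an open subgroup? This is the local form of the Hecke orbit problem
of Chai and Oort. By the local stabilizer principle \cite{Cha95,CO09},
the completion of a Hecke-stable subvariety of a Siegel modular variety
at a supersingular point is such a subset, for the group of polarized
automorphisms.

For a one-dimensional formal group, $R$ is the Lubin--Tate ring modulo
$p$. Chai \cite{Cha96} studied this action and conjectured that the only
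invariant primes are those of the height strata. The conjecture was
proved, over finite residue fields, in a recent preprint of OpenAI
\cite{OAI26}, which also proves the Hovey--Strickland conjecture.

In higher dimension, the rigidity theorems of Chai \cite{Cha08} and
Chai--Oort \cite{CO} describe invariant subvarieties of the central leaf
\emph{through the closed point}. D'Addezio and van Hoften \cite{DvH} used
them to prove the global Hecke orbit conjecture in Hodge type at odd
primes of good reduction. When $X_0$ is isoclinic, however, that leaf is
a point. The global theorem concerns algebraic subvarieties and does not
constrain formal ones. To our knowledge, no general answer was known for
isoclinic groups beyond the Lubin--Tate case and its dual.

We answer the question for all isoclinic groups, also in the presence of
additional structure. One motivation is the faithfulness proof in
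Zhao's work on mod $p$ representations \cite[\S~4]{Zha26}, which builds on
\cite{AWZ08,AW09}. There, an ideal stable under a compact group is first
microlocalized. It is then shown to be stable under infinitesimal
translations at each level of a Frobenius tower, the derivations being
supplied by $p^r$th powers of group elements. One outcome is that a
suitably microlocalized power series ring has no nontrivial invariant
ideals \cite[Lemma~4.7]{Zha26}. We prove an analogous statement along central
leaves.

A \emph{basic datum} consists of a nonzero quotient $A$ of $R$ and
finitely many crystalline tensors $s_i$ over $A$. These are sections of
tensor products of copies of the Dieudonn\'e crystal of $\cX_A$ and its
dual, on each of which Frobenius acts by a power of $p$. Let $D_0$ be the
isocrystal of $X_0$. Let $\Gamma\subseteq\Aut(X_0)$ be the subgroup
fixing the tensors at the closed point, and let $\fg_0\subseteq\End(D_0)$
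be the Lie algebra annihilating them. We require that
\begin{equation}\label{eq:basic}
 \Gamma\text{ preserves }\ker(R\to A),\qquad
 \text{the isocrystal }\fg_0\text{ has slope zero}.
\end{equation}
The main examples are the following.
\begin{itemize}
\item[(a)] $X_0$ is isoclinic, $A=R$, and there are no tensors.
\item[(b)] $A$ is the equicharacteristic deformation ring of a
supersingular principally polarized abelian variety, and the tensor is
the polarization.
\item[(c)] $p>2$, and $A$ is the completed local ring at a basic point of
the special fibre of a Shimura variety of Hodge type with hyperspecial
level. See \cite[\S~1.5]{Kis10} for the tensors and \cite{HP17} for the
action.
\end{itemize}

Let $x:A\to\kappa$ be a geometric point. Taylor expansion gives a map
$\mathsf T_x:R\to\kappa[[w_1,\ldots,w_N]]$ with $t_i\mapsto x(t_i)+w_i$.
The \emph{central leaf at $x$} is the set $\cC_x$ of points of
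$\Spec\kappa[[w]]$ lying over $\Spec A$ at which the geometric fibre of
$\mathsf T_x^*\cX$ is isomorphic to the base change of $\cX_x$. It is the
formal germ of a leaf in the sense of Oort \cite{Oor04}. We say that
$Z\subseteq\Spec A$ \emph{contains the leaf at $x$} if it contains the
image of $\cC_x$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
For any basic datum, a closed subset of $\Spec A$ is stable under an open
subgroup of $\Gamma$ if and only if it contains the central leaf at each
of its geometric points.
\end{theorem}

For ordinary points this gives a counterpart of Zhao's lemma.

\begin{corollary}[Corollary~\ref{cor:hasse}]
In cases \textup{(a)} and \textup{(b)}, every nonzero ideal of $A$ stable
under an open subgroup of $\Gamma$ contains a power of the Hasse
invariant.
\end{corollary}

For the proof, we pass to a point $x$ of the rigid
generic fibre over a complete field of characteristic $p$. We prove the
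stronger statement that the orbit of $x$ is analytically dense in its
leaf near $x$ (Theorem~\ref{thm:density}).

There are two steps. In the first, we show on each Frobenius
neighbourhood of $x$ that the ideal of the orbit is invariant under
translation along its own zero locus. The orbit closure is therefore a
subgroup of the leaf, given by a Lie algebra $\fn$ in isocrystals. In the
second, we show that the derivations $\lim p^{-r}(\gamma^{p^r}-1)$ force
$\fn$ to be as large as possible. Zhao obtains enough derivations from
explicit determinants. These are not available here, because the linear
coordinates on a leaf need not converge. We use instead a linear form
whose coefficients are overconvergent Witt vectors.

Several ideas are borrowed. The group structure on completed leaves
comes from \cite{CS17,Kim19,CO}. Proving linearity first and then
identifying the Lie algebra is the scheme of \cite{DvH}. The deduction of
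local homogeneity from a dense orbit is modelled on Gromov's open-dense
theorem \cite{Gro88}. The overconvergent form is a relative version of de
Jong's reverse slope filtration \cite{dJ98}. We do not use the results of
\cite{OAI26,CO,DvH}.

Section~\ref{sec:background} collects facts on deformations and
Dieudonn\'e theory. Sections~\ref{sec:control} and~\ref{sec:derivations}
carry out the two steps. Section~\ref{sec:main} deduces the theorem and
its consequences.

\section{Background}\label{sec:background}

\subsection{Deformations}

For a map of $k$-algebras $x:R\to B$, put $\cX_x=x^*\cX$ and
$\mathsf T_x(f)=\sum_\alpha x(\partial^{[\alpha]}f)w^\alpha\in B[[w]]$,
where $\partial^{[\alpha]}$ are the Hasse derivatives. We write $x+z$ for
the specialization of $\mathsf T_x$ at $w=z$ whenever it converges. We
use four standard facts.
\begin{itemize}
\item[(D1)] If $I\subset B$ and $I^{n+1}=0$, reduction modulo $I$ is
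injective on homomorphisms of $p$-divisible groups, and its cokernel is
killed by $p^n$ \cite[Lemma~1.1.3]{Kat81}. In particular, quasi-isogenies
lift uniquely.
\item[(D2)] If $I\subset B$ is nilpotent, then $z\mapsto\cX_{x+z}$ is a
bijection from $I^{\oplus N}$ to the isomorphism classes of lifts of
$\cX_x\bmod I$. Indeed, the Kodaira--Spencer map of $\cX$ is an
isomorphism at the closed point, hence over $R$. The claim follows from
Grothendieck--Messing theory \cite[Ch.~V]{Mes72} by induction over
square-zero extensions.
\item[(D3)] Over an algebraically closed field, a $p$-divisible group is
determined up to isomorphism by its $p^n$-torsion, for an $n$ depending
only on $p$ and the height \cite[\S~1]{Oor04}. Homomorphisms do not
change under extension of algebraically closed fields.
\item[(D4)] Over a strictly henselian perfect local ring, passage to the
special fibre is an equivalence from $p$-divisible groups with constant
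Newton polygon, up to isogeny, to $p$-divisible groups over the residue
field, up to isogeny \cite[Lemma~4.3.15]{CS17}; see also \cite{OZ02}.
\end{itemize}

Let $\iota:\cX_x\to\cX_{x'}$ be an isomorphism over $B$. By (D2), there
is a unique invertible substitution $\phi_\iota\in B[[w]]^N$, without
constant term, for which $\iota$ lifts to isomorphisms
\begin{equation}\label{eq:phi}
 \cX_{x+w}\cong\cX_{x'+\phi_\iota(w)}
 \quad\text{over }B[w]/(w)^n\text{ for all }n.
\end{equation}
Its formation respects composition and base change. If $B=\kappa$ is an
algebraically closed field, (D1) shows that $\Aut(\cX_x)$ acts through a
\emph{finite} group on each Frobenius neighbourhood
$\kappa[w]/(w^{p^n})$, where $(w^{p^n})=(w_1^{p^n},\ldots,w_N^{p^n})$.
Likewise, the action of $\Aut(X_0)$ on $R$ is continuous. For a
continuous local map $x$ and $\gamma\in\Aut(X_0)$, there is an
isomorphism $\gamma_x:\cX_x\to\cX_{\gamma x}$ congruent to $\gamma$ modulo
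the ideal generated by $x(\fm_R)$. The series $\phi_{\gamma_x}$ is the
Taylor expansion of $\gamma$ at $x$.

\begin{lemma}\label{lem:flat}
Let $x:R\to\kappa$ be a geometric point of $\Spec A$, with kernel
$\fp\subset R$. Then $\mathsf T_x:R_\fp\to\kappa[[w]]$ is faithfully flat,
and the image of $\cC_x$ in $\Spec A$ depends only on $\fp$.
\end{lemma}

\begin{proof}
With $t'=t+w$, the ring $(R/\fp)[[w]]=(R/\fp)[[t']]$ is flat over
$k[[t']]$. Its completed localization at $(w)$ is $\Frac(R/\fp)[[w]]$.
A field extension induces a faithfully flat map of power series rings,
which gives the first claim. By (D3), enlarging $\kappa$ replaces $\cC_x$
by its inverse image, which gives the second.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $X$ be a $p$-divisible group over an algebraically closed field $C$,
and let $B\supseteq C$ be a strictly henselian perfect local domain. Let
$X'$ be a $p$-divisible group over $B$ whose geometric generic fibre is
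isomorphic to that of $X_B$. Then any isomorphism between the special
fibres lifts uniquely to an isomorphism $X_B\to X'$.
\end{lemma}

\begin{proof}
The Newton polygon of $X'$ is constant by semicontinuity. By (D4), the
given isomorphism lifts uniquely to a quasi-isogeny $\iota$. By (D3),
there is a self-quasi-isogeny $j$ of $X$ such that $\iota j$ is an
isomorphism at the geometric generic point. The locus where a
quasi-isogeny and its inverse are isogenies is closed
\cite[Prop.~2.9]{RZ96}, so $\iota j$ is an isomorphism. The special fibre
then shows that $j\in\Aut(X)$.
\end{proof}

\subsection{Dieudonn\'e theory}\label{subsec:dieudonne}

We use covariant Dieudonn\'e crystals, with Frobenius $F$ normalized so
that $\Q_p/\Z_p$ has slope $0$ and $\mu_{p^\infty}$ has slope $-1$. The
Frobenius of a ring of periods is written $\varphi$. Let $C$ be an
algebraically closed field of characteristic $p$, and put $K=W(C)[1/p]$.
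Isocrystals over $C$ form a semisimple category.

For a semiperfect ring $B$, put $\mathbb B(B)=A_{\mathrm{cris}}(B)[1/p]$.
A \emph{test ring} is a $C$-algebra with a single prime ideal which is a
quotient of a perfect ring by a finitely generated ideal. For an
isocrystal $\fa$ and a test ring $B$, put
\[
 \bV(\fa)(B)=(\fa\otimes_K\mathbb B(B))^{F=1}.
\]
Over a test ring the Dieudonn\'e functor is fully faithful up to isogeny
\cite[Thm.~A]{SW13}. So if $H$ is a $p$-divisible group over $C$ with
isocrystal $\fa$, then
\[
 \bV(\fa)(B)=T_pH(B)[1/p]=\varprojlim_{p}H(B).
\]
This group is unchanged under nilpotent thickenings. Its projection to
$H(B)$ has kernel $T_pH(B)$.

Let $X$ be a $p$-divisible group over $C$. Decompose its isocrystal as
$M=M_1\oplus\cdots\oplus M_m$, with slopes $\lambda_1<\cdots<\lambda_m$
and $h_i=\dim M_i$, and put
\[
 \fu=\bigoplus_{i<j}\Hom(M_j,M_i).
\]
The slopes of $\fu$ lie in $[-1,0)$. By \cite[\S\S~4.1--4.2]{CS17},
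\[
 \End(X_B)[1/p]=\End(X)[1/p]\oplus\bV(\fu)(B),
\]
and the second summand is the kernel of reduction to the residue field.
Moreover, there are a connected $p$-divisible group $\mathcal H$ with
isocrystal $\fu$ and an integer $c$, independent of $B$, with
\begin{equation}\label{eq:bounded}
 \End(X_B)\cap\bV(\fu)(B)\subseteq p^{-c}T_p\mathcal H(B).
\end{equation}
Here $\mathcal H$ is a product of internal Hom groups of the isoclinic
isogeny factors of $X$.

\begin{lemma}\label{lem:product}
Let $L\supset C$ be a complete algebraically closed field whose valuation
is nontrivial, but trivial on $C$. Let $B=\cO_L/\varpi_L$ with
$0\ne\varpi_L\in\fm_L$. If $\fa$ and $\fb$ have negative slopes, then
$\bV(\fa)(B)\otimes_{\Q_p}\bV(\fb)(B)\to\bV(\fa\otimes\fb)(B)$ is
surjective.
\end{lemma}

\begin{proof}
Choose $n$ such that $\fa$ and $\fb$ have bases of eigenvectors for
$F^n$, with eigenvalues of the form $p^{-j}$, $j\geq1$. By Galois
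descent, $\bV(\fa)(B)\otimes\Q_{p^n}=(\fa\otimes\mathbb B(B))^{F^n=1}$.
This is a direct sum of spaces $\mathbb B(B)^{\varphi^n=p^j}$, and
similarly for $\fb$ and $\fa\otimes\fb$. Every element of
$\mathbb B(B)^{\varphi^n=p^j}$ is a product of $j$ elements of
$\mathbb B(B)^{\varphi^n=p}$ by \cite[Thm.~6.2.1]{FF18}.
\end{proof}

\subsection{Overconvergent Witt vectors}\label{subsec:witt}

Suppose now that $C$ is complete for a nontrivial valuation $\val$. For
$\epsilon>0$, let $K_\epsilon\subset K$ be the ring of sums
$\sum p^i[a_i]$ with $i+\epsilon\val(a_i)\to\infty$. The minimum of these
numbers defines a valuation $\val_\epsilon$ on $K_\epsilon$, and
$K^\dagger=\bigcup_\epsilon K_\epsilon$ is a subfield of $K$
\cite[\S\S~4.1--4.2]{KL15}. Let $\Omega_\epsilon$ be the completion of
$\Frac K_\epsilon$. If $0\ne\varpi_1\in\cO_C$ and
$\epsilon\val(\varpi_1)\geq2$, then
$\val_\epsilon([\varpi_1]^n/n!)\geq0$ for all $n$. The inclusion of
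$W(\cO_C)$ therefore extends to a $p$-adically continuous map
\begin{equation}\label{eq:omega}
 \mathbb B(\cO_C/\varpi_1)\longrightarrow\Omega_\epsilon.
\end{equation}

\section{Control of the orbit ideal}\label{sec:control}

Fix a basic datum. Let $C\supset k$ be algebraically closed and complete
for a nontrivial valuation which is trivial on $k$. Let $\fD$ be the open
unit polydisc over $C$ with coordinates $t_i$. The group $\Gamma$ acts on
$\fD$ by isometric analytic automorphisms. Fix a local map of
$k$-algebras $x:A\to\cO_C$, viewed as a point of $\fD$. Put
$X=\cX_x\otimes C$, and define $M$ and $\fu$ as in
Section~\ref{subsec:dieudonne}.

\subsection{The orbit closure}

Let $I_x$ be the ideal of germs of analytic functions at $x$ which vanish
at $\gamma x$ for all $\gamma$ close to $1$.

\begin{lemma}\label{lem:germ}
There are a Tate algebra $T=C\langle y_1,\ldots,y_d\rangle$, an immersion
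$\xi:\operatorname{Sp}T\to\fD$ with $\xi(0)=x$ and image $Y$, and an open
subgroup $\Gamma_1$ with $\Gamma_1x\subset Y$, such that:
\begin{itemize}
\item[\textup{(i)}] $I_x$ is the ideal of the germ of $Y$ at $x$;
\item[\textup{(ii)}] each $\gamma\in\Gamma_1$ maps this germ onto the
germ of $Y$ at $\gamma x$;
\item[\textup{(iii)}] for any countable family of nonzero $f_i\in T$,
there is $\gamma\in\Gamma_1$ with $f_i(\gamma x)\ne0$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
The ring of germs is noetherian. Choose a closed polydisc around $x$ on
which generators of $I_x$ converge. Choose an open subgroup $\Gamma'$
such that $\Gamma'x$ lies in their zero set in this polydisc. Then
$\Gamma'$ preserves the polydisc, and hence the reduced Zariski closure
$Y'$ of $\Gamma'x$ in it. The germ of $Y'$ at $x$ has ideal $I_x$. The
smooth locus of $Y'$ is nonempty, Zariski open and $\Gamma'$-stable, so
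it contains $x$. Take for $Y$ a polydisc neighbourhood of $x$ in $Y'$,
and take $\Gamma_1\subseteq\Gamma'$ small. This gives (i) and (ii).

Suppose that $f\in T$ vanishes at $\gamma x$ for all $\gamma$ near some
$\gamma_0\in\Gamma_1$. By (i) and (ii), $f$ vanishes on the germ of $Y$
at $\gamma_0x$, so $f=0$. Thus (iii) follows from Baire's theorem for the
compact group $\Gamma_1$.
\end{proof}

Write $\xi(y)=x+\eta(y)$, and put
\[
 S=C[[y]],\qquad P=S^{\mathrm{perf}},\qquad
 S_n=S/(y^{p^n}),\qquad P_n=P/(y^{p^n})\quad(n\geq0).
\]
These rings are $R$-algebras through $\xi:R\to T$.

\begin{lemma}\label{lem:iota}
The geometric generic fibre of $\cX_T$ is isomorphic to the base change
of $X$. There is a unique isomorphism $\iota:X_P\to\cX_P$ lifting the
identity of $X$.
\end{lemma}

\begin{proof}
The scheme of isomorphisms $X[p^n]_T\to\cX[p^n]_T$ is of finite type over
$T$. Its image in $\Spec T$ is constructible and contains the dense set
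$\Gamma_1x$, so it contains the generic point. Now apply (D3) and
Lemma~\ref{lem:constant}.
\end{proof}

\subsection{The Frobenius tower}

Since $\xi$ is an immersion, the map
\[
 T[w]/(w^{p^n})\longrightarrow T[y']/(y'^{p^n}),\qquad
 w\longmapsto\eta(y+y')-\eta(y),
\]
is surjective. Its kernel $J_n$ is a direct summand as a $T$-module. We
write $J_{n,B}$ for its base change to a $T$-algebra $B$, and $J_n(z)$
for its fibre at $z\in Y$. Thus $J_n(z)$ is the ideal of $Y$ in the $n$th
Frobenius neighbourhood of $z$.

\begin{proposition}\label{prop:control}
For every $n$ we have $\phi_\iota^*J_{n,P}=J_n(x)\otimes_CP$.
Consequently there is an invertible substitution $\theta\in P[[y']]^d$,
without constant term, such that
\begin{equation}\label{eq:translation}
 \eta(y)+\phi_\iota(\eta(y'))=\eta(y+\theta(y')).
\end{equation}
\end{proposition}

\begin{proof}
Let $\overline T$ be the integral closure of $T$ in an algebraic closure
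of $\Frac T$. By Lemma~\ref{lem:iota}, there is an isomorphism $\iota'$
from $X$ to $\cX$ over $\Frac\overline T$. It and its inverse involve
only countably many coefficients. Hence $\iota'$ is an isomorphism over
$B=\overline T[f_1^{-1},f_2^{-1},\ldots]$ for some nonzero $f_i\in T$.

The ideal $\phi_{\iota'}^*J_{n,B}$ defines a morphism $q$ from $\Spec B$
to a Grassmannian of the $C$-vector space $C[w]/(w^{p^n})$. Let $O_n$ be
the orbit of $J_n(x)$ under $\Aut(X)$. It is a finite set of $C$-points.
We claim that $q$ sends the generic point into $O_n$.

If not, $q^{-1}(O_n)$ is a proper closed subset. Since $B$ is algebraic
over $T$, this subset lies in the zero locus of some nonzero $f_0\in T$.
By Lemma~\ref{lem:germ}(iii), choose $\gamma$ with $f_i(\gamma x)\ne0$
for all $i\geq0$. Evaluation at $\gamma x$ extends to a map $B\to C$.
There $\iota'$ specializes to an isomorphism $X\to\cX_{\gamma x}\otimes C$,
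which equals $\gamma_xj$ for some $j\in\Aut(X)$. By
Lemma~\ref{lem:germ}(ii), the value of $q$ at this point is
\[
 \phi_j^*\phi_{\gamma_x}^*J_n(\gamma x)=\phi_j^*J_n(x)\in O_n.
\]
This contradicts $f_0(\gamma x)\ne0$ and proves the claim.

Over an algebraic closure of $\Frac S$, the isomorphisms $\iota$ and
$\iota'$ differ by an element of $\Aut(X)$. So $\phi_\iota^*J_{n,P}$ is
generically a $C$-point of the Grassmannian. Since $P$ is a domain, it is
constant. At the closed point $\iota$ is the identity, so the constant
value is $J_n(x)$. The maps induced by $\phi_\iota^*$ on the quotients
$P[y']/(y'^{p^n})$ are compatible isomorphisms, and their limit is
$\theta$.
\end{proof}

\subsection{The group of translations}\label{subsec:group}

Let $L\supset C$ be any field as in Lemma~\ref{lem:product}. Its
valuation is trivial on $C$, so formal power series over $C$ can be
evaluated on $\fm_L$. For $z\in\fm_L^{\oplus N}$ put $X_z=\cX_{x+z}$, a
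$p$-divisible group over $\cO_L$. Let $\cC(L)$ be the set of $z$ for which
$X_z\otimes L\cong X_L$.

For $z\in\cC(L)$, Lemma~\ref{lem:constant} gives a unique isomorphism
$\iota_z:X_{\cO_L}\to X_z$ lifting the identity. If
$0\ne\varpi_L\in\fm_L$ divides $z$, its source and target coincide modulo
$\varpi_L$. Its reduction is therefore an element
\[
 g_z\in1+\bV(\fu)(\cO_L/\varpi_L).
\]
This group and this element are independent of $\varpi_L$ by (D1). We
abbreviate $\bV(\fa)(\cO_L/\varpi_L)$ to $\bV_L(\fa)$. By
Lemma~\ref{lem:iota}, $\eta(b)\in\cC(L)$ for all $b\in\fm_L^{\oplus d}$.
Put
\[
 \Sigma=\{g_{\eta(b)}:b\in\fm_L^{\oplus d}\}.
\]

\begin{proposition}\label{prop:group}
The map $z\mapsto g_z$ is injective on $\cC(L)$, and $\Sigma$ is a group.
\end{proposition}

\begin{proof}
If $g_z=g_{z'}$, then $\iota_{z'}\iota_z^{-1}$ is an isomorphism which is
the identity modulo some $\varpi_L$. By (D2), $z\equiv z'$ modulo every
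power of $\varpi_L$.

Now let $z=\eta(b)$ and $z'=\eta(b')$, and let $\varpi_L$ divide $b$ and
$b'$. The map $P\to\cO_L$ given by $y=b$ sends $\iota$ to $\iota_z$, and
sends $\theta$ to an invertible substitution $\theta_b$. By
\eqref{eq:translation},
\[
 z'':=z+\phi_{\iota_z}(z')=\eta(b+\theta_b(b')).
\]
Putting $w=z'$ in \eqref{eq:phi} and passing to the limit gives an
isomorphism $\psi:X_{z'}\to X_{z''}$ congruent to $\iota_z$ modulo
$\varpi_L$. By uniqueness $\iota_{z''}=\psi\iota_{z'}$, so
$g_{z''}=g_zg_{z'}$. Since $b'\mapsto b+\theta_b(b')$ is bijective, we
get $g_z\Sigma=\Sigma$. Finally, $1=g_0\in\Sigma$.
\end{proof}

\subsection{Linearity}\label{subsec:linearity}

Let $\rho:X_{S_n}\to\cX_{S_n}$ be the quasi-isogeny lifting the identity,
and put
\[
 g=\rho^{-1}\iota\in1+\bV(\fu)(P_n)=1+\bV(\fu)(P_0).
\]
The specialization of $g$ at $y=b$ is $g_{\eta(b)}$. We have
$P_0=C[y^{1/p^\infty}]/(y)$. Writing $\sy=[y]$, the ring
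$A_{\mathrm{cris}}(P_0)$ is the $p$-adic completion of the free
$W(C)$-module on the elements $\sy^\alpha/\lfloor\alpha\rfloor!$, for
$\alpha\in\N[1/p]^d$. Expand
\[
 \log g=\sum_\alpha a_\alpha\sy^\alpha,\qquad a_\alpha\in\fu.
\]
Let $\fn\subseteq\fu$ be the Lie subalgebra over $K$ generated by the
$a_\alpha$. It is a subisocrystal, because $Fa_\alpha=a_{p\alpha}$. By
construction $\Sigma\subseteq\exp\bV_L(\fn)$.

To prove equality we need a lemma on formal groups. Below, formal schemes
are formal spectra of complete noetherian local $C$-algebras with residue
field $C$. Their $\cO_L$-points are local maps of $C$-algebras.

\begin{lemma}\label{lem:image}
Let $H$ be a connected $p$-divisible group over $C$, viewed as a formal
group. Let $f:\Spf S\to H$ be a morphism whose image $\Sigma'$ on
$\cO_L$-points is a subgroup. Then $f$ factors through a $p$-divisible
subgroup $H'$ with $H'(\cO_L)=\Sigma'$.
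\end{lemma}

\begin{proof}
Choose an integral closed formal subscheme $H'\subseteq H$ of maximal
dimension with $H'(\cO_L)\subseteq\Sigma'$. We claim that a morphism from
a reduced formal scheme to $H$ factors through $H'$ whenever it sends all
$\cO_L$-points into $\Sigma'$. A nonzero function on a reduced formal
scheme is nonzero on some arc. So it suffices to treat an arc
$c:\Spf C[[s]]\to H$.

Suppose that $c$ does not factor through $H'$, and consider
\[
 H'\times\Spf C[[s]]\longrightarrow H,\qquad (h,s)\longmapsto h-c(s).
\]
Its fibre over the origin is $c^{-1}(H')$, which is artinian. Hence the
map is finite, and its image is integral of dimension $\dim H'+1$. Every
$\cO_L$-point of the image lifts, because $L$ is algebraically closed and
$\cO_L$ is integrally closed. All these points therefore lie in
$\Sigma'$, contrary to maximality. This proves the claim.

Apply the claim to $f$ and to the difference map on the reduced formal
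scheme $H'\times H'$. It follows that $H'(\cO_L)=\Sigma'$ and that $H'$
is a subgroup. A reduced formal group over $C$ is smooth. Multiplication
by $p$ on $H'$ has finite kernel, so $H'$ is $p$-divisible.
\end{proof}

\begin{proposition}\label{prop:linear}
We have $\Sigma=\exp\bV_L(\fn)$.
\end{proposition}

\begin{proof}
Put $\fa=\fn/[\fn,\fn]$, and extend the quotient map to a map of
isocrystals $\mathrm{pr}:\fu\to\fa$. For $u\in1+\bV(\fu)(B)$ put
$\ab(u)=\mathrm{pr}(\log u)$. This is a homomorphism on
$\exp\bV(\fn)(B)$. The logarithm is a fixed polynomial with rational
coefficients. So \eqref{eq:bounded} lets us choose a connected
$p$-divisible group $H$ with isocrystal $\fa$ such that
$\ab(u)\in T_pH(B)$ whenever $u$ is an automorphism of $X_B$.

We first descend $\ab(g)$ to $S$. Let $f_n\in H(P_n)$ be its image. Let
$g_1,g_2$ and $\iota_1,\iota_2$ be the two pullbacks of $g$ and $\iota$ to
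the test ring $P_n\otimes_{S_n}P_n$. Since $\rho$ is defined over $S_n$,
the element $g_1^{-1}g_2=\iota_1^{-1}\iota_2$ is an automorphism. Hence
$\ab(g_2)-\ab(g_1)$ lies in $T_pH$, and the two pullbacks of $f_n$ agree.
By faithfully flat descent, $f_n\in H(S_n)$. These points define a
morphism $f:\Spf S\to H$.

Multiplication by $p$ is bijective on $H(\cO_L)$, since $H$ is connected
and $\cO_L$ is perfect. Thus
\[
 \bV_L(\fa)=\varprojlim_n\bV(\fa)(\cO_L/\varpi_L^n)
 \longrightarrow H(\cO_L)
\]
is an isomorphism. It sends $\ab(g_{\eta(b)})$ to $f(b)$. By
Proposition~\ref{prop:group} and Lemma~\ref{lem:image}, $f$ factors
through a $p$-divisible subgroup $H'$ with $\ab(\Sigma)=H'(\cO_L)$.

Let $\fa'$ be the isocrystal of $H'$. The image of $\ab(g)$ in
$\bV(\fa/\fa')$ lies in $\varprojlim_nT_p(H/H')(P_n)$. This group is
zero, because $H/H'$ is connected and $\varprojlim_nP_n$ is reduced.
Hence every $\mathrm{pr}(a_\alpha)$ lies in $\fa'$. These elements span
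$\fa$, so $\fa'=\fa$ and $\ab(\Sigma)=\bV_L(\fa)$.

Finally let $\fn=\fn^1\supseteq\fn^2\supseteq\cdots$ be the lower central
series, and put $\mathcal G^j=\exp\bV_L(\fn^j)$. Then
$\mathcal G^j/\mathcal G^{j+1}=\bV_L(\fn^j/\fn^{j+1})$, and commutators
induce the bracket
\[
 \bV_L(\fa)\otimes_{\Q_p}\bV_L(\fn^j/\fn^{j+1})
 \longrightarrow\bV_L(\fn^{j+1}/\fn^{j+2}).
\]
This map is surjective by Lemma~\ref{lem:product} and semisimplicity. By
induction, $\Sigma\cap\mathcal G^j$ surjects onto
$\mathcal G^j/\mathcal G^{j+1}$ for every $j$. Hence
$\Sigma=\mathcal G^1$.
\end{proof}

\section{Derivations from the group action}\label{sec:derivations}

Let $\fg\subseteq\End(M)$ be the annihilator of the tensors at $x$. In
this section we use the slope condition in \eqref{eq:basic} to prove that
$\fu\cap\fg\subseteq\fn$.

\subsection{Expansions and horizontal sections}

For a free module $V$ of rank $\dim M$, put
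\[
 E(V)=\Bigl(\bigotimes_{i=1}^{m}
      \textstyle\bigwedge^{h_1+\cdots+h_i}V\Bigr)^{\otimes m}.
\]
The smallest slope $\lambda$ of $E(M)$ has multiplicity one, so it is an
integer. Let $\pi_0$ be a nonzero linear form on $E(M)$ which kills the
summands of larger slope.

\begin{lemma}\label{lem:minors}
For every linear form $\chi$ on $\fu$, there is $v\in E(M)$ such that
$\pi_0(\exp(a)v)=\chi(a)$ as polynomial functions of $a\in\fu$.
\end{lemma}

\begin{proof}
Choose a basis adapted to the slope decomposition, so that $u=\exp(a)$ is
block upper unitriangular. The $i$th exterior power contributes the
maximal minors of the first $h_1+\cdots+h_i$ rows of $u$. Up to sign,
these include $1$ and every entry of the $i$th block row to the right of
the diagonal block. So every polynomial of degree at most $m$ in the
entries of $u$ has the form $\pi_0(uv)$. The function $\chi(\log u)$ is
such a polynomial.
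\end{proof}

Put $P^+=\cO_C\langle y\rangle^{\mathrm{perf}}\subset P$. The ring $W(P)$
is the $p$-adic completion of $\bigcup_nW(C)[[\sy^{1/p^n}]]$. Likewise,
$W(P^+)$ is the $p$-adic completion of
$\bigcup_nW(\cO_C)\langle\sy^{1/p^n}\rangle$. Here the series are
restricted for the $(p,[\varpi])$-adic topology, where
$0\ne\varpi\in\fm_C$. Indeed, both completions are $p$-torsion-free and
have the right perfect reduction.

Thus every $f\in W(P)$ has an expansion $\sum f_\alpha\sy^\alpha$, which
is preserved by the map $W(P)\to\mathbb B(P_0)$. For $f\in W(P^+)$, the
coefficients lie in $W(\cO_C)$ and tend to zero. Its specialization at
$b\in\cO_C^{\oplus d}$ is $\sum f_\alpha[b]^\alpha$. We also have
$W(P^+)[1/p]\cap W(P)=W(P^+)$.

Let $\cM$ be the Dieudonn\'e module of $\cX$ over $W(P^+)$, and put
$\cE=E(\cM)$. Write $\cM_b$ and $\cE_b$ for their specializations at
$y=b$. These are free $W(\cO_C)$-modules, and $\cM_0\otimes K=M$.

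\begin{lemma}\label{lem:taylor}
In a suitable basis of $\cE$, there is a matrix series
$\tau=\sum_{\alpha\in\N^d}\tau_\alpha\sy^\alpha$, with each
$p^{|\alpha|}\tau_\alpha$ defined over $W(\cO_C)$, such that:
\begin{itemize}
\item[\textup{(i)}] $\tau$ is the map
$\cE_0\otimes\mathbb B(P_0)\to\cE\otimes\mathbb B(P_0)$ induced by
$\rho$;
\item[\textup{(ii)}] if $\epsilon\val(\varpi_1)\geq2$ and $\varpi_1$
divides $b$, then $\tau(b)=\sum\tau_\alpha[b]^\alpha$ converges over
$\Omega_\epsilon$. It is the map
$\cE_0\otimes\Omega_\epsilon\to\cE_b\otimes\Omega_\epsilon$ induced,
through \eqref{eq:omega}, by the equality of $\cX_x$ and $\cX_{\xi(b)}$
modulo $\varpi_1$.
\end{itemize}
\end{lemma}

\begin{proof}
The crystal of $\cX$ is a free $W(k)[[t]]$-module with a topologically
quasi-nilpotent integrable connection $\nabla$ \cite[\S~2.2]{dJ95}. Fix a
basis, and apply $E$. Taking Teichm\"uller lifts of the coefficients of
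$\xi$ gives a map $\tilde\xi:W(k)[[t]]\to W(\cO_C)\langle\sy\rangle$.
Pullback along $\tilde\xi$ gives a basis of $\cE$. Both comparison maps
are given on a basis vector $e$ by the Taylor formula
\[
 e\longmapsto\sum_{\beta\in\N^N}\tilde\xi^*(\nabla^\beta e)\,
 \frac{\delta^\beta}{\beta!},\qquad
 \delta=\tilde\xi(t)|_{\sy=0}-\tilde\xi(t).
\]
The assertions follow because $\delta\in(\sy)$ and
$v_p(\beta!)\leq|\beta|$.
\end{proof}

\subsection{An overconvergent linear form}

We are free to shrink $Y$ by rescaling $y$, and to shrink $\Gamma_1$
accordingly. This enlarges $P^+$ and does not change $P$, $P_0$ or $\fn$.

\begin{lemma}\label{lem:form}
After shrinking $Y$, there are $0\ne\varpi\in\fm_C$ and a linear form
\begin{equation}\label{eq:form}
 \pi=\sum_{j\geq0}p^j[\varpi]^{-j-1}\pi^{(j)},\qquad
 \pi^{(j)}\in\Hom(\cE,W(P^+)),
\end{equation}
with the following properties:
\begin{itemize}
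\item[\textup{(i)}] $\pi\circ\iota$ is a multiple of $\pi_0$ over
$W(P)[1/p]$;
\item[\textup{(ii)}] for every $b\in\cO_C^{\oplus d}$, the specialization
$\pi(b)$ is nonzero and kills the summands of $\cE_b\otimes K$ of slope
greater than $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Phi=p^{-\lambda}F$. In the lattice $\cE_0\otimes W(C)$, choose a
primitive vector $v_0$ with $\Phi v_0=v_0$. Scale $\pi_0$ so that it is
primitive and $\pi_0(v_0)=p^c$ for some $c\geq0$. Since $\Phi^n\to0$ on
$\ker\pi_0$, we have
\begin{equation}\label{eq:contraction}
 p^c\Phi^nv-\varphi^n(\pi_0v)\,v_0\longrightarrow0
\end{equation}
$p$-adically, uniformly for $v\in\cE_0\otimes W(P)$.

The map $\iota$ is an isomorphism of lattices over the local ring $W(P)$.
So there are a basis vector $e$ of $\cE$ and a coordinate form $\ell$ for
which $\mu=\ell(\iota v_0)$ and $\nu=\pi_0(\iota^{-1}e)$ are units. Define
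\[
 \pi_n=p^c\varphi^{-n}\circ\ell\circ\Phi^n,\qquad
 \Delta_n=\pi_n(e)\qquad(n\geq1).
\]
Each $\pi_n$ is a linear form with coefficients in $W(P^+)[1/p]$. By
\eqref{eq:contraction}, $\pi_n-\varphi^{-n}(\mu)\pi_0\iota^{-1}\to0$.
Hence there is $n_0$ such that, for $n\geq n_0$, the coefficients of
$\pi_n$ lie in $W(P^+)$ and
\[
 \overline\Delta_n=\overline\mu^{\,1/p^n}\,\overline\nu\in P^+\cap P^\times,
\]
where bars denote reduction modulo $p$. Moreover,
\[
 \pi:=\nu^{-1}\pi_0\iota^{-1}=\lim_n\pi_n/\Delta_n .
\]
This form satisfies (i).

We now bound the denominators. Shrink $Y$ so that
$\overline\Delta_{n_0}$ and $\overline\Delta_{n_0+1}$ lie in
$C^\times\cdot(P^+)^\times$. Since
\[
 \overline\Delta_{n+2}/\overline\Delta_{n+1}
 =(\overline\Delta_{n+1}/\overline\Delta_n)^{1/p},
\]
all $\overline\Delta_n$ with $n\geq n_0$ lie in this group, and their
Gauss valuations are bounded. Choose $\varpi$ with
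$\varpi/\overline\Delta_n\in P^+$ for all such $n$. The expansion
\[
 \Delta_n^{-1}=\sum_{j\geq0}[\overline\Delta_n]^{-j-1}
               ([\overline\Delta_n]-\Delta_n)^j
\]
shows that $\pi_n/\Delta_n$ has the shape \eqref{eq:form}. By induction
on the $p$-adic order, an element $f\in W(P)$ has this shape if and only
if $[\varpi]^jf\in W(P^+)+p^jW(P)$ for all $j\geq1$. This condition is
$p$-adically closed, so $\pi$ satisfies it.

Finally, $\pi(b)(e)=1$, and each $\Delta_n(b)$ with $n\geq n_0$ is a unit
of $W(C)$. The forms $\pi_n(b)$ tend to zero on vectors of slope greater
than $\lambda$. This proves (ii).
\end{proof}

\subsection{The Lie algebra of the orbit closure}

\begin{proposition}\label{prop:large}
We have $\fu\cap\fg\subseteq\fn$.
\end{proposition}

\begin{proof}
Let $\chi$ be a linear form on $\fu$ vanishing on $\fn$, and choose $v$
as in Lemma~\ref{lem:minors}. We must show that $\chi$ vanishes on
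$\fu\cap\fg$.

We begin with a formal identity. Over $\mathbb B(P_0)$ we have
$\tau=\iota g^{-1}$. By Lemma~\ref{lem:form}(i), $\pi\tau v$ is a
multiple of $\pi_0(g^{-1}v)=-\chi(\log g)=0$. Expand
\[
 \pi\tau=\sum_{\alpha\in\N[1/p]^d}\Theta_\alpha\sy^\alpha .
\]
Then $\Theta_\alpha(v)=0$ for every $\alpha$. Since $\tau$ has integer
exponents, each $\Theta_\alpha$ is a \emph{finite} sum of products of
coefficients of $\pi$ and $\tau$. So $\Theta_\alpha$ is defined over the
field $K^\dagger$. It follows that $v$ is a $K$-linear combination of
vectors $v'\in\cE_0\otimes K^\dagger$ killed by all $\Theta_\alpha$. Fix
such a $v'$.

Next we evaluate on the orbit. Choose $\epsilon$ so small that $v'$ is
defined over $K_\epsilon$ and $\epsilon\val(\varpi)\leq1/2$. Put
$\Omega=\Omega_\epsilon$, and choose $\varpi_1\ne0$ with
$\epsilon\val(\varpi_1)\geq2$. The coefficients of the $j$th term of
\eqref{eq:form} have $\val_\epsilon\geq(j-1)/2$, and for fixed $j$ they
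tend to zero. Hence the expansion of $\pi$ converges in $\Omega$ at
$\sy=[b]$, with value $\pi(b)$. Together with Lemma~\ref{lem:taylor}, this
gives
\[
 \pi(b)\tau(b)v'=\sum_\alpha\Theta_\alpha(v')[b]^\alpha=0
 \qquad\text{whenever $\varpi_1$ divides $b$}.
\]
For $\gamma$ in a small open subgroup $\Gamma_2$, we have
$\gamma x=\xi(b)$ for such a $b$. By Lemma~\ref{lem:form}(ii), the forms
$\pi(b)\gamma_x$ and $\pi(0)$ are nonzero and have the same kernel over
$K$. Both are defined over $K_\epsilon$, so they are proportional over
$\Omega$. Therefore
\begin{equation}\label{eq:orbit}
 \pi(0)\bigl(\gamma_x^{-1}\tau(b)v'\bigr)=0\qquad(\gamma\in\Gamma_2).
\end{equation}

To interpret this, let $\varpi_2\in\fm_C$ divide $\varpi_1$ and all
$x(t_i)$. Let $\rho_0$ be the quasi-isogeny from $X_0$ to $\cX_x$ over
$\cO_C/\varpi_1$ which is the identity modulo $\varpi_2$. By (D1), the
reduction of $\gamma_x$ modulo $\varpi_1$ is $\rho_0\gamma\rho_0^{-1}$.
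Thus $\tau(b)^{-1}\gamma_x$ is the action of $\gamma$ through the
identification
\[
 \rho_0:D_0\otimes\Omega\xrightarrow{\ \sim\ }\cM_0\otimes\Omega .
\]
This identification matches the tensors. Indeed, over
$\mathbb B(\cO_C/\varpi_1)$ the difference of two corresponding tensors is
an eigenvector of $F$ with nonzero eigenvalue, or zero. It vanishes over
$\mathbb B(\cO_C/\varpi_2)$. A power of $\varphi$ factors through the
latter ring, so a power of $F$ kills the difference, and the difference
is zero.

We can now differentiate. By \eqref{eq:orbit}, the $\Omega$-span of
$\Gamma_2v'$ lies in $\ker\pi(0)$. For $a\in\fg_0^{F=1}$, we have
$\exp(p^ra)\in\Gamma_2$ for large $r$. So this span is stable under
\[
 a=\lim_{r\to\infty}p^{-r}\bigl(\exp(p^ra)-1\bigr).
\]
Since $\fg_0$ has slope zero, these elements span $\fg_0$. Consequently
\[
 \pi(0)(a_1\cdots a_jv')=0\qquad(j\geq0)
\]
for all $a_1,\ldots,a_j\in\End(\cM_0)$ annihilating the tensors. This
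identity lies in $K_\epsilon$, so it also holds in $K$. Such
endomorphisms span $\fg$ over $K$. By linearity, the identity holds for
all $a_i\in\fg$, with $v$ in place of $v'$. Since $\pi(0)$ is a nonzero
multiple of $\pi_0$, we get $\chi(a)=\pi_0(\exp(a)v)=0$ for
$a\in\fu\cap\fg$.
\end{proof}

\section{The main theorem and its consequences}\label{sec:main}

We first combine the two steps.

\begin{theorem}\label{thm:density}
Fix a basic datum, and let $x:A\to\cO_C$ be as in
Section~\ref{sec:control}. The zero set of $I_x$ in $\Spec C[[w]]$ is the
central leaf $\cC_x$.
\end{theorem}

\begin{proof}
The zero set is $\Spec S$, embedded by $w=\eta(y)$. It lies over
$\Spec A$ by \eqref{eq:basic}, and it lies in $\cC_x$ by
Lemma~\ref{lem:iota}.

Conversely, let $\mathfrak q\in\cC_x$. A noetherian local domain is
dominated by a discrete valuation ring in some extension field. So there
are a field $L$ as in Lemma~\ref{lem:product} and a local map
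$C[[w]]\to\cO_L$ with kernel $\mathfrak q$. It corresponds to a point
$z\in\cC(L)$ such that $x+z$ factors through $A$.

Pull back the tensors of $X_z$ by $\iota_z$. The results are Frobenius
eigenvectors, with eigenvalues powers of $p$, in the base change to
$W(\cO_L)[1/p]$ of an isocrystal over $C$. By the Dieudonn\'e--Manin
theorem they are defined over $K$. Reduction to the residue field shows
that they are the tensors of $X$. The equality of $X_z$ and $X$ modulo
$\varpi_L$ also matches the tensors. Hence $g_z$ fixes them, and
\[
 \log g_z\in\bV_L(\fu\cap\fg)\subseteq\bV_L(\fn)
\]
by Proposition~\ref{prop:large}. Proposition~\ref{prop:linear} gives
$g_z=g_{\eta(b)}$ for some $b$, and Proposition~\ref{prop:group} gives
$z=\eta(b)$. Thus $\mathfrak q\in\Spec S$.
\end{proof}

\begin{theorem}\label{thm:main}
Fix a basic datum, and let $Z\subseteq\Spec A$ be closed. The following
are equivalent:
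\begin{itemize}
\item[\textup{(i)}] $Z$ is stable under an open subgroup of $\Gamma$;
\item[\textup{(ii)}] $Z$ contains the leaf at each of its geometric
points;
\item[\textup{(iii)}] $Z$ contains the leaf at a geometric generic point
of each of its irreducible components.
\end{itemize}
\end{theorem}

\begin{proof}
Let $I\subset R$ be the radical ideal of $Z$, and let $\fp\in Z$. As
above, $\fp$ is the kernel of a local map $x:A\to\cO_C$ for a suitable
$C$. By Lemma~\ref{lem:flat}, we may use this $x$ to test containment of
the leaf.

If (i) holds, then $\mathsf T_x(I)\subseteq I_x$, and
Theorem~\ref{thm:density} gives (ii). Clearly (ii) implies (iii).

Assume (iii), and let $\fp$ be a generic point of $Z$. Then $I$ maps to
zero in $S$, hence in $T$. So $I$ vanishes at $\gamma x$ for every
$\gamma\in\Gamma_1$, which means that $\gamma^*I$ vanishes at $\fp$.
Intersect these subgroups over the finitely many generic points. The
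resulting open subgroup satisfies $\gamma^*I\subseteq I$.
\end{proof}

For a $p$-divisible group $X_1$ over $k$, let $\cC(X_1)\subseteq\Spec A$
be the set of points where the geometric fibre of $\cX$ is isomorphic to
the base change of $X_1$. The next statement is the direct local analogue
of the Hecke orbit conjecture.

\begin{corollary}\label{cor:leaf}
A prime $\fp\in\cC(X_1)$ is stable under an open subgroup of $\Gamma$ if
and only if no prime strictly contained in $\fp$ belongs to $\cC(X_1)$.
\end{corollary}

\begin{proof}
If $x$ lies over $\fp$, then $\cC_x$ is the inverse image of $\cC(X_1)$.
By Lemma~\ref{lem:flat}, its image is $\cC(X_1)\cap\Spec A_\fp$. Apply
Theorem~\ref{thm:main} to $Z=\operatorname V(\fp)$.
\end{proof}

When $\dim X_0=1$, the leaves are the open height strata. So
Corollary~\ref{cor:leaf} recovers the classification of invariant primes
modulo $p$ in \cite{OAI26}.

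\begin{corollary}\label{cor:hasse}
In cases \textup{(a)} and \textup{(b)}, every nonzero ideal of $A$ stable
under an open subgroup of $\Gamma$ contains a power of the Hasse
invariant.
\end{corollary}

\begin{proof}
The stabilizer of each minimal prime of the ideal is closed of finite
index, hence open. The ring $A$ is a domain. The open set where the Hasse
invariant does not vanish is the ordinary leaf. By
Corollary~\ref{cor:leaf}, it contains no nonzero prime with open
stabilizer. So the Hasse invariant lies in the radical of the ideal.
\end{proof}

\begin{corollary}
In case \textup{(a)}, let $\fp\subset R$ be a prime stable under an open
subgroup. Suppose that the fibre of $\cX$ at $\fp$ has slopes
$\lambda_1<\cdots<\lambda_m$, with multiplicities $h_1,\ldots,h_m$. Then
\[
 \dim R/\fp\geq\sum_{i<j}h_ih_j(\lambda_j-\lambda_i).
\]
\end{corollary}

\begin{proof}
Let $x$ lie over $\fp$. By flatness, the inverse image of
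$\operatorname V(\fp)$ in $\Spec\kappa[[w]]$ has dimension
$N-\operatorname{ht}\fp=\dim R/\fp$. It contains $\cC_x$. By (D2),
$\cC_x$ is the leaf in the universal deformation space of $\cX_x$, and
its dimension is the right-hand side \cite{Oor09}.
\end{proof}

In case (a), the classification extends to mixed characteristic by the
usual period map argument, which goes back to Gross and Hopkins
\cite{HG94}.

\begin{corollary}
Let $X_0$ be isoclinic, with universal deformation ring $W(k)[[t]]$. The
radical ideals stable under an open subgroup of $\Aut(X_0)$ are the zero
ideal and the ideals of the closed subsets of $\Spec R$ described in
Theorem~\ref{thm:main}.
\end{corollary}

\begin{proof}
Suppose that such an ideal does not contain $p$. Then it has a zero $x$
in the open unit polydisc over a finite extension $K'$ of $W(k)[1/p]$.
The period map to a Grassmannian of $D_0$ is equivariant and \'etale
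\cite[Prop.~5.17]{RZ96}. Use it to identify a neighbourhood of $x$ with
an open subset of the Grassmannian. For $f$ in the ideal,
$a\mapsto f(\exp(a)x)$ is a convergent power series near zero in
$\End(D_0)\otimes K'$. It vanishes on $p^r\End(X_0)$ for large $r$. Since
$X_0$ is isoclinic, this is the $\Z_p$-span of a basis, so the series is
zero. The map $a\mapsto\exp(a)x$ is a submersion, and hence $f=0$.
\end{proof}

\end{document}
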